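\documentclass[leqno,10pt]{amsart}
\usepackage{amssymb}
\usepackage{latexsym}
\usepackage[all]{xy}

\theoremstyle{plain}
\newtheorem{Theorem}{Theorem}[section]
\newtheorem{Proposition}[Theorem]{Proposition}
\newtheorem{Lemma}[Theorem]{Lemma}
\newtheorem{Corollary}[Theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{Definition}[Theorem]{Definition}
\newtheorem{Remark}[Theorem]{Remark}
\numberwithin{equation}{section}

\newcommand{\OO}{\mathcal{O}}
\newcommand{\AAA}{\mathcal{A}}
\newcommand{\CCC}{\mathcal{C}}
\newcommand{\DDD}{\mathcal{D}}
\newcommand{\III}{\mathcal{I}}
\newcommand{\MMM}{\mathcal{M}}
\newcommand{\PPP}{\mathcal{P}}
\newcommand{\GG}{\mathbb{G}}
\newcommand{\uni}{\mathbf{1}}
\newcommand{\HR}{\widehat{R}}
\newcommand{\dq}{/\!\!/}
\newcommand{\QC}{\operatorname{QC}}
\newcommand{\Coh}{\operatorname{Coh}}
\newcommand{\APerf}{\operatorname{APerf}}
\newcommand{\Perf}{\operatorname{Perf}}
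\newcommand{\Mod}{\operatorname{Mod}}
\newcommand{\CAlg}{\operatorname{CAlg}}
\newcommand{\Map}{\operatorname{Map}}
\newcommand{\Fun}{\operatorname{Fun}}
\newcommand{\Ind}{\operatorname{Ind}}
\newcommand{\Spec}{\operatorname{Spec}}
\newcommand{\Sym}{\operatorname{Sym}}
\newcommand{\Tot}{\operatorname{Tot}}
\newcommand{\Isom}{\operatorname{Isom}}
\newcommand{\colim}{\operatorname{colim}}
\newcommand{\Proof}{{\sl Proof.}\quad}
\newcommand{\QED}{\hfill$\Box$\par\medskip}

\begin{document}

\title{Tannaka duality for higher Artin stacks}
\author{Claude}
\date{Autonomous unpublished manuscript}

\maketitle

\setcounter{tocdepth}{1}
\tableofcontents

\section{Introduction}

In this paper, we determine, in characteristic zero, which higher Artin stacks satisfy Tannaka duality.
Informally, a higher Artin stack $X$ is an algebraic moduli space whose points have automorphisms, automorphisms of automorphisms, and so on.
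At a point $x$ these form algebraic groups $\pi_1(X,x),\pi_2(X,x),\ldots$.
The basic example is the moduli stack of objects in a dg category \cite{TVa}, where an object $E$ has $\pi_1=\operatorname{Aut}(E)$ and $\pi_i=\operatorname{Ext}^{1-i}(E,E)$ for $i\ge2$.

Let us first recall what is known and where the known methods stop.
Write $\QC(X)^{\le0}$ for the $\infty$-category of connective quasi-coherent complexes on $X$.
Pullback defines a map
\begin{equation}
\label{tannakamap}
\Map(S,X)\longrightarrow \Fun^\otimes(\QC(X)^{\le0},\QC(S)^{\le0})
\end{equation}
to the $\infty$-category of colimit-preserving symmetric monoidal functors.
Tannaka duality is the assertion that this map is an equivalence.
For $1$-stacks with affine diagonal, Lurie \cite{Lu}, \cite{DAG} proved such a statement for functors that preserve flatness.
Further versions are due to Fukuyama--Iwanari \cite{FI}, Bhatt \cite{Bh} and Bhatt--Halpern-Leistner \cite{BHL}; see also Mundinger--Sahai \cite{MS} for derived algebraic geometry in arbitrary characteristic.
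Hall and Rydh \cite{HR} treated noetherian $1$-stacks with affine stabilizers, for locally excellent $S$ and functors between categories of coherent sheaves.
Stefanich \cite{Ste} removed all conditions on the functors when $X$ is quasi-compact with quasi-affine diagonal.
For higher stacks, Tannakian theory goes back to To\"en \cite[Section 5]{ToH}.
The theorems in that setting concern gerbes, that is, stacks all of whose points are locally isomorphic: see \cite[Sections 4 and 5]{DAG}, \cite{Wa}, \cite{NT} and \cite{AC}.

Neither group of results applies to a higher stack whose homotopy groups vary from point to point, such as the stack of perfect complexes.
The method for gerbes uses the Postnikov tower, whose stages are no longer algebraic when the homotopy groups jump.
The usual method for $1$-stacks chooses an atlas $\pi:U\to X$ and builds a morphism from the algebra $F(\pi_*\OO_U)$.
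For a higher stack, $\pi_*$ may have infinite cohomological dimension and may fail to preserve colimits.
Moreover, $1$-affineness in the sense of Gaitsgory already fails for $K(\GG_a,4)$ \cite[Section 2.5]{Gai}.
This leaves the following question:
\begin{center}
For which higher Artin stacks $X$ is (\ref{tannakamap}) an equivalence?
\end{center}

{\it Special stacks and Tannaka duality.}
Following To\"en \cite{ToG}, we call an Artin stack {\it special} if, at every geometric point, $\pi_1$ is affine and $\pi_i$ is unipotent for $i\ge2$.
This pointwise condition is the answer.
We prove the following (see Theorem~\ref{main}, and Section~\ref{artinsec} for the finiteness conventions):

\begin{Theorem}
\label{intromain1}
Let $k$ be a field of characteristic zero, and let $X$ be a derived higher Artin stack locally of finite type over $k$.
Then $X$ is special if and only if
\[
\Map(S,X)\longrightarrow \Fun^\otimes(\QC(X)^{\le0},\QC(S)^{\le0})
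\]
is an equivalence for every prestack $S$ over $k$. Here morphisms and functors are taken over $k$.
\end{Theorem}

The functors are not assumed to preserve flat or almost perfect objects, and $S$ is arbitrary.
We assume neither compact generation nor finite cohomological dimension for $X$.

\vspace{2mm}

{\it The method.}
As in \cite{HR}, we stratify $X$ and glue along formal neighborhoods of the strata.
A generic stratum is a tower of $K(\GG_a^r,i)$-gerbes over a $1$-stack.
At each step of the tower, $\QC$ is the left completion of a module category with respect to a $t$-structure.
This is a relative form of a result of Lurie \cite[Section 4.5]{DAG}, and it settles the case of a stratum.

The main work is the gluing.
Let $F$ be a tensor functor with values in $R$-modules, which comes from a point of $X$ over $R/f$ and over $R[1/f]$.
The formal point along $f=0$ gives, locally, a point $y$ over the completion $\HR$.
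We do not know at this stage that $F$ takes coherent sheaves to complete modules, so we obtain only a natural transformation $F_{\HR}\to y^*$.
It is invertible because every monoidal natural transformation between two pullback functors is invertible.
We then descend from $\HR$ to a smooth cover of $R$.
Here we use Tannaka duality for the fibers of an atlas, which holds by induction on the geometric level.

\vspace{2mm}

{\it Application to moduli of objects.}
Theorem~\ref{intromain1} has the following consequences (see Section~\ref{appsec}):

\begin{Corollary}
\label{intromain2}
\begin{enumerate}
\item The assignment $X\mapsto \QC(X)^{\le0}$ is fully faithful on special Artin stacks locally of finite type over $k$.
\item Let $\MMM_{\mathcal{B}}$ be the moduli stack of objects in a $k$-linear dg category $\mathcal{B}$ of finite type.
Families of objects over a prestack $S$ are the same as tensor functors $\QC(\MMM_{\mathcal{B}})^{\le0}\to\QC(S)^{\le0}$.
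\end{enumerate}
\end{Corollary}

Two questions are not treated here.
The first is the case of positive characteristic, where one should presumably use the $\Theta$-categories of \cite{NT} in place of symmetric monoidal categories.
The second is whether stacks that are not special, such as the classifying stack of an abelian variety, can be recovered from their sheaves of categories.

\vspace{2mm}

The sections are arranged in the following way.
Section~\ref{Pre} fixes notation and collects standard facts.
Section~\ref{tensorsec} establishes the general properties of the prestack of tensor functors.
In Section~\ref{specialsec} we reduce the duality to two propositions and prove the one about generic strata.
The other one, about gluing, is proved in Section~\ref{gluesec}.
In Section~\ref{conversesec} we prove the converse and deduce Theorem~\ref{intromain1} and Corollary~\ref{intromain2}.

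\section{Preliminaries}
\label{Pre}

Throughout, $k$ is a field of characteristic zero.

\subsection{Notation}

We work with $\infty$-categories as in \cite{HA} and \cite{SAG}, but we index $t$-structures cohomologically.

\begin{itemize}
\item A {\it ring} is a connective commutative algebra in $\Mod_k$. It is {\it discrete} if it is an ordinary $k$-algebra.
Algebras over a ring on which we evaluate functors are also connective. A {\it prestack} is an accessible functor from rings to spaces.

\item $\QC(S)^{\le0}$, $\APerf(S)^{\le0}$, $\Perf(S)^{\le0}$: the connective quasi-coherent, almost perfect and perfect complexes on a prestack $S$. Each is defined as a limit over all $\Spec R\to S$.

\item A {\it tensor category} is a presentably symmetric monoidal $\infty$-category under $\Mod_k^{\le0}$.
A {\it tensor functor} is a colimit-preserving symmetric monoidal functor under $\Mod_k^{\le0}$.
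We write $\Fun^\otimes$ for the $\infty$-category of tensor functors.
The symbol $\Fun^\otimes_{\mathrm{rex}}$ denotes $k$-linear symmetric monoidal functors that preserve finite colimits.

\item $\CCC_{[n]}$: the full subcategory of $n$-truncated objects of $\CCC$.

\item A {\it nilpotent thickening} is a map of rings which on $H^0$ is surjective with nilpotent kernel.

\item For $f_1,\ldots,f_r\in H^0(R)$, we put $R_n=R\otimes_{k[t_1,\ldots,t_r]}k[t_1,\ldots,t_r]/(t_1^n,\ldots,t_r^n)$, where $t_j\mapsto f_j$, and $\HR=\lim_nR_n$.
For a single element $f$ we write $R\dq f$ for $R_1$.

\item An {\it excision square} is the square formed by $R$, $R'$, $R[1/f]$ and $R'[1/f]$, for a map of rings $R\to R'$ with $R\dq f\simeq R'\dq f$.
It is a pullback square. The main example is $R'=\HR$.
\end{itemize}

\subsection{Artin stacks}
\label{artinsec}

We use $m$-geometric derived stacks in the sense of \cite{TVe}; the $(-1)$-geometric ones are the affine ones.
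The classical truncation $X_{\mathrm{cl}}\to X$ is a closed immersion, and $X$ is {\it classical} if it is an equivalence.
A classical stack is {\it of finite type} if it is $m$-geometric for some $m$, has a smooth atlas by an affine scheme of finite type over $k$, and has quasi-compact iterated diagonals.
This is called strongly of finite presentation in \cite{ToG}.

\begin{Definition}
An {\it Artin stack locally of finite type} is a derived stack which is a filtered union of geometric open substacks whose classical truncations are of finite type.
From now on we simply say {\it Artin stack}.

Let $K$ be an algebraically closed field over $k$ and let $x\in X(K)$.
For $i\ge1$, the fppf homotopy sheaf $\pi_i(X,x)$ of $X_{\mathrm{cl}}$ is a group scheme of finite type over $K$ \cite[Corollaire 2.9]{ToG}.
We say that $X$ is {\it special} if, for all such $x$, the group $\pi_1(X,x)$ is affine and $\pi_i(X,x)$ is unipotent for $i\ge2$.
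\end{Definition}

We will use the following standard facts.

\begin{enumerate}
\item[(A1)] An Artin stack $X$ is an \'etale sheaf and satisfies $X(R)\simeq\lim_nX(\tau^{\ge-n}R)$.
It preserves the fiber product of any two nilpotent thickenings with the same target \cite[Vol.~II, Chapter 1, Section 7]{GR}.

\item[(A2)] Let $Y$ be a smooth geometric stack over a ring $A$, quasi-compact with quasi-compact iterated diagonals, and regard it as a functor on $A$-algebras.
It commutes with filtered colimits \cite[Section 2.3]{TVa}.
Its points lift along square-zero extensions by connective modules, and $\pi_0Y(C)\to\pi_0Y(H^0(C))$ is bijective.
The last two assertions follow from (A1), since $\mathbb{L}_{Y/A}$ is perfect with connective dual.

\item[(A3)] The $t$-structure on $\QC(X)$ is left and right complete and compatible with filtered colimits, and smooth pullbacks are $t$-exact \cite[Vol.~I, Chapter 3, Section 1.5]{GR}.
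For a morphism $p$ of classical stacks of finite type, the restriction of $p_*$ to $\QC^{\ge n}$ commutes with filtered colimits and with flat base change.
For an almost perfect complex $N$ on such a stack, $\Map(N,-)$ commutes with filtered colimits in $\QC^{\ge n}$ (see \cite[Appendix A]{HLP}).
\end{enumerate}

We also use Tannaka duality for $1$-stacks in the following form.
The $k$-linear statement follows from the cited one by taking fibers over $\Map(S,\Spec k)$.

\begin{Theorem}[{\cite[Theorem 1.0.3]{Ste}}]
\label{onestack}
Let $X$ be a classical Artin $1$-stack of finite type with affine diagonal.
For affine $S$, the map \textup{(\ref{tannakamap})} identifies $\Map(S,X)$ with the space of tensor functors $\QC(X)^{\le0}\to\QC(S)^{\le0}$.
\end{Theorem}

\subsection{Descent for connective modules}

\begin{Proposition}
\label{descent}
The functor $R\mapsto\Mod_R^{\le0}$ is an \'etale sheaf.
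It carries the following diagrams to limit diagrams: Postnikov towers, fiber products of two nilpotent thickenings, and excision squares.
Moreover, every almost perfect $\HR$-module $P$ satisfies $P\simeq\lim_nP\otimes_{\HR}R_n$, and
\[
\APerf(\HR)^{\le0}\simeq\lim_n\APerf(R_n)^{\le0}.
\]
\end{Proposition}

\Proof
For descent, Postnikov towers and fiber products, see \cite[Section D.6.3, 19.2.1.5, 16.2.0.2]{SAG}.
For completions, see \cite[Sections 7.3.5, 8.3.4, 8.3.5]{SAG}.
For excision squares, the statement for $\Mod_R$ is \cite[7.4.0.1]{SAG} (see also \cite{Bh}).
It remains to check that an $R$-module $M$ is connective if $M\otimes_RR'$ and $M[1/f]$ are.
Being a pullback of connective modules, $M$ lies in $\Mod_R^{\le1}$.
The module $N=H^1(M)$ is $f$-power torsion, so that $N\otimes_RR'\simeq N$.
Hence $N\simeq H^1(M\otimes_RR')=0$.
\QED

\section{The prestack of tensor functors}
\label{tensorsec}

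No stack in this section is assumed to be special.

\subsection{Tensor functors and left completions}

\begin{Definition}
Let $X$ be an Artin stack. For a ring $R$, let $T_X(R)$ be the underlying space of $\Fun^\otimes(\QC(X)^{\le0},\Mod_R^{\le0})$.
The assignment $x\mapsto x^*$ gives a map $X\to T_X$. We say that $X$ is {\it Tannakian} if this map is an equivalence.

Let $F\in T_X(R)$. For an $R$-algebra $C$, write $F_C\in T_X(C)$ for the image of $F$, and $L_F(C)$ for the fiber of $X(C)\to T_X(C)$ over $F_C$.
We say that $F$ is {\it effective} if $L_F(C)$ is contractible for every $R$-algebra $C$.
\end{Definition}

Thus $X$ is Tannakian exactly when every $F$ is effective.
By right completeness, $\QC(X)$ is the stabilization of $\QC(X)^{\le0}$.
We therefore regard a point of $T_X(R)$ also as a right $t$-exact tensor functor $\QC(X)\to\Mod_R$.

\begin{Remark}
\label{Tdescent}
By Proposition~\ref{descent}, $T_X$ is an \'etale sheaf. It carries Postnikov towers, fiber products of two nilpotent thickenings, and excision squares to limit diagrams.
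\end{Remark}

The next lemma says that tensor functors to $\Mod_R^{\le0}$ depend only on the left completion of their source.

\begin{Lemma}
\label{completion}
Let $\CCC\to\CCC'$ be a tensor functor which induces an equivalence $\CCC_{[n]}\to\CCC'_{[n]}$ for every $n\ge0$.
Then $\Fun^\otimes(\CCC',\Mod_R^{\le0})\simeq\Fun^\otimes(\CCC,\Mod_R^{\le0})$.
\end{Lemma}

\Proof
The construction $\CCC\mapsto\CCC_{[n]}$ is the tensor product with an idempotent algebra, the $\infty$-category of $n$-truncated spaces \cite[4.8.1.22, 4.8.2.15]{HA}.
Hence, if $\DDD\simeq\lim_n\DDD_{[n]}$, the space of tensor functors $\CCC\to\DDD$ is the limit of the spaces of tensor functors $\CCC_{[n]}\to\DDD_{[n]}$.
Apply this to $\DDD=\Fun(\Delta^j,\Mod_R^{\le0})$ for $j\ge0$.
\QED

\subsection{Immersions and nilpotent thickenings}

Let $A$ be a commutative algebra in a tensor category $\CCC$, and let $F:\CCC\to\DDD$ be a tensor functor.
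By \cite[4.8.5.21]{HA}, there is an equivalence
\begin{equation}
\label{modules}
\{\text{extensions of $F$ along $\CCC\to\Mod_A(\CCC)$}\}\simeq\Map_{\CAlg(\DDD)}(F(A),\uni).
\end{equation}

\begin{Lemma}
\label{immersion}
Let $g:Y\to X$ be a closed immersion or a quasi-compact open immersion of Artin stacks, and put $A=g_*\OO_Y$.
\begin{enumerate}
\item Let $\DDD$ be $\Mod_R$ or $\Fun(\Delta^1,\Mod_R)$, and let $F:\QC(X)\to\DDD$ be a right $t$-exact tensor functor.
The space of right $t$-exact extensions of $F$ along $g^*$ is $\Map_{\CAlg(\DDD)}(F(A),\uni)$.
\item The square
\begin{equation}
\label{square}
\vcenter{\xymatrix{
Y\ar[r]\ar[d] & T_Y\ar[d]\\
X\ar[r] & T_X
}}
\end{equation}
is a pullback. In particular, if $Y$ is Tannakian, then every point in the image of $T_Y\to T_X$ is effective.
\end{enumerate}
\end{Lemma}

\Proof
Since $g$ is quasi-affine, $g_*$ commutes with base change and $\QC(Y)\simeq\Mod_A(\QC(X))$ \cite[Section 3.2]{DAG}.
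The category $\QC(Y)^{\le0}$ is generated under colimits by $g^*\QC(X)^{\le0}$.
For a closed immersion this follows from the bar resolution.
For an open immersion we have $N\simeq g^*\tau^{\le0}g_*N$ whenever $N$ is connective.
Thus every extension of $F$ is right $t$-exact, and (1) follows from (\ref{modules}).
For $x\in X(R)$, the space of lifts of $x$ to $Y$ is also $\Map_{\CAlg(\Mod_R)}(x^*A,R)$. This proves (2).
\QED

\begin{Lemma}
\label{support}
Let $X$ be a classical Artin stack, $i:Z\to X$ a classical closed substack, and $j:X^\circ\to X$ its complement.
The fiber $\Gamma_Z$ of $\OO_X\to j_*\OO_{X^\circ}$ lies in the smallest stable subcategory of $\QC(X)$ which contains $i_*\QC(Z)$ and is closed under colimits.
Consequently, a point $F\in T_X(R)$ with $F(i_*\OO_Z)=0$ lifts to $T_{X^\circ}(R)$.
\end{Lemma}

\Proof
The object $\Gamma_Z$ lies in $\QC(X)^{\ge0}$ and is the colimit of its truncations $\tau^{\le n}\Gamma_Z$.
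Its cohomology sheaves vanish on $X^\circ$.
As $X$ is locally noetherian, each of them is the union of the subsheaves killed by the powers of the ideal of $Z$.
This proves the first assertion.
If $F(i_*\OO_Z)=0$, then $F$ kills every $i_*\OO_Z$-module, and hence kills $\Gamma_Z$.
So $F(j_*\OO_{X^\circ})\simeq R$, and Lemma~\ref{immersion} applies.
\QED

\begin{Lemma}
\label{nil}
Let $R\to\overline{R}$ be a nilpotent thickening and let $F\in T_X(R)$.
If $F_{\overline{R}}$ is effective, then $F$ is effective.
\end{Lemma}

\Proof
By (A1) and Remark~\ref{Tdescent}, $L_F$ preserves limits of Postnikov towers and fiber products of two nilpotent thickenings.
So it suffices to show that $L_F(C)$ is contractible when the $R$-algebra $C$ has bounded cohomology.
Let $I$ be the kernel of $H^0(R)\to H^0(\overline{R})$, and put $C_0=H^0(C)/IH^0(C)$.
This is an $\overline{R}$-algebra, so $L_F$ is contractible on all $C_0$-algebras.

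Filter the cohomology groups of $C$ by the powers of $I$.
By \cite[Section 7.4.1]{HA}, the map $C\to C_0$ becomes a finite composite of square-zero extensions $C''\to C'$ of $R$-algebras, each by a connective $C_0$-module $M$.
We have
\[
C'\oplus M[1]\simeq C'\times_{C_0}(C_0\oplus M[1]),\qquad C''\simeq C'\times_{C'\oplus M[1]}C'.
\]
If $L_F(C')$ is contractible, these formulas show in turn that $L_F(C'\oplus M[1])$ and $L_F(C'')$ are contractible.
\QED

\subsection{Almost perfect complexes}

The use of almost perfect complexes in this subsection follows Bhatt and Halpern-Leistner \cite{BHL}, who treat $1$-stacks with quasi-affine diagonal.

\begin{Lemma}
\label{aperf}
Let $X$ be a classical stack of finite type.
\begin{enumerate}
\item Every object of the heart of $\QC(X)$ is a filtered union of coherent subsheaves.
\item Put $\PPP=\APerf(X)^{\le0}$. Restriction gives an equivalence
\[
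\Fun^\otimes(\QC(X)^{\le0},\Mod_R^{\le0})\simeq\Fun^\otimes_{\mathrm{rex}}(\PPP,\Mod_R^{\le0}).
\]
If $X$ is smooth over $k$, the same holds for $\PPP=\Perf(X)^{\le0}$.
\end{enumerate}
\end{Lemma}

\Proof
We prove (1) by the argument of \cite[15.4]{LMB}.
Let $\pi:U\to X$ be a smooth affine atlas and let $M$ lie in the heart.
Write $\pi^*M$ as the union of its coherent subsheaves $N_\alpha$.
Let $M_\alpha$ be the inverse image of $H^0(\pi_*N_\alpha)$ under $M\to H^0(\pi_*\pi^*M)$.
Then $M=\bigcup M_\alpha$ by (A3).
The inclusion $\pi^*M_\alpha\to\pi^*M$ factors through $N_\alpha$, so $M_\alpha$ is coherent.

We prove (2). By (A3), the functor $\Ind(\Coh(X)^{[-n,0]})\to\QC(X)^{[-n,0]}$ is fully faithful for every $n$.
We show that it is essentially surjective by induction on $n$, the case $n=0$ being (1).
An object $M$ of the target is the fiber of a map $\tau^{\ge1-n}M\to H^{-n}(M)[n+1]$.
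By induction and (A3), this map is a filtered colimit of maps from objects of $\Coh(X)^{[1-n,0]}$ to coherent sheaves placed in degree $-n-1$.
The fibers of these maps lie in $\Coh(X)^{[-n,0]}$, and their colimit is $M$.

Now let $N\in\PPP$. In the cofiber sequence $\tau^{\le-n-1}N\to N\to\tau^{\ge-n}N$ in $\PPP$, the first term is an $(n+1)$-fold suspension and the last term is $n$-truncated.
So $\tau^{\ge-n}N$ is the $n$-truncation of $N$ in $\Ind(\PPP)$.
It follows that $\Ind(\PPP)_{[n]}=\Ind(\Coh(X)^{[-n,0]})$.
Thus Lemma~\ref{completion} applies to $\Ind(\PPP)\to\QC(X)^{\le0}$.
\QED

\begin{Proposition}
\label{groupoid}
Let $X$ be an Artin stack and let $x,y\in X(R)$.
Every morphism $\alpha:x^*\to y^*$ of tensor functors is an equivalence.
\end{Proposition}

\Proof
We regard $\alpha$ as a right $t$-exact tensor functor $\QC(X)\to\Fun(\Delta^1,\Mod_R)$.
Base change to $H^0(R)$ is conservative on connective modules, so we may assume that $R$ is discrete.
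Then $\alpha$ extends along $g^*$ for any immersion $g$ as in Lemma~\ref{immersion} through which both $x$ and $y$ factor.
Indeed, $\alpha(g_*\OO)$ is the unit if $g$ is open, and it is a connective algebra whose $H^0$ is the unit if $g$ is closed.
We may therefore assume that $X$ is classical and of finite type.

It is enough to prove that $\alpha_N$ is an equivalence for coherent sheaves $N$.
Indeed, Lemma~\ref{aperf}~(1) then gives the assertion for bounded complexes, and right $t$-exactness gives it for all connective complexes.
For coherent $N$, the cofiber of $\alpha_N$ is an almost perfect $R$-module.
By Nakayama's lemma we may assume that $R$ is a field.

We now use noetherian induction on $X$, which we may take to be reduced.
Let $j:X^\circ\to X$ be a dense open substack which is smooth over $k$, and let $i:Z\to X$ be its reduced complement.
The morphism $\alpha$ gives maps of algebras
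\[
x^*i_*\OO_Z\to y^*i_*\OO_Z,\qquad x^*j_*\OO_{X^\circ}\to y^*j_*\OO_{X^\circ}.
\]
A nonzero algebra receives no map from the zero algebra.
Hence $x$ lies in $Z$ if $y$ does, and $x$ lies in $X^\circ$ if $y$ does.
In the first case we conclude by induction.
In the second case we may replace $X$ by $X^\circ$.
Then coherent sheaves are dualizable, and a morphism of symmetric monoidal functors is invertible on dualizable objects.
\QED

\begin{Proposition}
\label{formal}
Let $X$ be a classical stack of finite type, and let $\HR=\lim_nR_n$ be the completion of a ring along finitely many elements.
\begin{enumerate}
\item For $F\in T_X(\HR)$ and $y\in X(\HR)$, the map $\Map(F,y^*)\to\lim_n\Map(F_{R_n},y^*_{R_n})$ between spaces of morphisms of tensor functors is an equivalence.
\item If $X$ is Tannakian, then $X(\HR)\simeq\lim_nX(R_n)$.
\end{enumerate}
\end{Proposition}

\Proof
Put $\DDD=\Mod_{\HR}^{\le0}$ and $\widehat{\DDD}=\lim_n\Mod_{R_n}^{\le0}$.
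Let $\mathcal{E}\subset\Fun(\Delta^1,\DDD)$ be the full subcategory of arrows whose target is almost perfect.
By Proposition~\ref{descent}, the functor $\DDD\to\widehat{\DDD}$ is an equivalence on mapping spaces with almost perfect target.
Hence we have a symmetric monoidal equivalence
\[
\mathcal{E}\simeq\big(\DDD\times\APerf(\HR)^{\le0}\big)\times_{\widehat{\DDD}\times\widehat{\DDD}}\Fun(\Delta^1,\widehat{\DDD}).
\]
Apply $\Fun^\otimes_{\mathrm{rex}}(\APerf(X)^{\le0},-)$ and take fibers over $(F,y^*)$. By Lemma~\ref{aperf}, this gives (1).

If $X$ is Tannakian, every point of $T_X$ preserves almost perfect objects.
By Lemma~\ref{aperf}, $X(C)$ is then the underlying space of $\Fun^\otimes_{\mathrm{rex}}(\APerf(X)^{\le0},\APerf(C)^{\le0})$ for every ring $C$.
So (2) follows from Proposition~\ref{descent}.
\QED

\section{Tannaka duality for special stacks}
\label{specialsec}

\subsection{The statement}

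\begin{Theorem}
\label{sufficient}
Every special Artin stack is Tannakian.
\end{Theorem}

The proof rests on the following two propositions.

\begin{Proposition}
\label{generic}
Let $X$ be a nonempty reduced special classical stack of finite type.
Then $X$ has a nonempty Tannakian open substack.
\end{Proposition}

\begin{Proposition}
\label{gluing}
Let $m\ge0$, and assume that every $(m-1)$-geometric special classical stack of finite type is Tannakian.
Let $X$ be an $m$-geometric special classical stack of finite type, and let $Z\subset X$ be a classical closed substack with complement $X^\circ$.
If $Z$ and $X^\circ$ are Tannakian, then $X$ is Tannakian.
\end{Proposition}

{\it Proof of Theorem~\ref{sufficient}.}
We first treat $m$-geometric classical stacks of finite type, by induction on $m$.
For $m=-1$ the stack is affine, and the assertion is (\ref{modules}).
Let $m\ge0$. The empty stack is Tannakian, so let $X$ be nonempty.
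By noetherian induction, we may assume that every classical closed substack $Z\neq X$ is Tannakian.
If $X$ is not reduced, we apply Proposition~\ref{gluing} with $Z=X_{\mathrm{red}}$.
If $X$ is reduced, we apply it with $X^\circ$ given by Proposition~\ref{generic}.

Now let $X$ be general and let $F\in T_X(R)$. We must show that $F$ is effective.
By Lemma~\ref{nil}, we may assume that $R$ is discrete.
Then $F(H^0(\OO_X))$ is a connective algebra whose $H^0$ is $R$.
By Lemma~\ref{immersion}, $F$ lifts to $T_{X_{\mathrm{cl}}}(R)$, and we may assume that $X$ is classical.
Write $X$ as a filtered union of open substacks $X_\lambda$ of finite type, with reduced complements $Z_\lambda$.
The filtered colimit of the algebras $\OO_{Z_\lambda}$ in $\QC(X)$ is zero.
Hence $F(\OO_{Z_\lambda})=0$ for some $\lambda$.
By Lemma~\ref{support}, $F$ lifts to $T_{X_\lambda}(R)$. It is effective by the first part and Lemma~\ref{immersion}.
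\QED

We prove Proposition~\ref{generic} in the remainder of this section, and Proposition~\ref{gluing} in Section~\ref{gluesec}.

\subsection{Gerbes with vector groups}

Let $V$ be a finite dimensional $k$-vector space and let $i\ge2$.
The stack $K(V,i)$ sends $R$ to $\Omega^\infty(V\otimes_kR[i])$.
It is the geometric realization of the simplicial vector group $K_\bullet$ which corresponds to $V[i]$ under the Dold--Kan equivalence. Note that $K_0=K_1=0$.
Since $k$ has characteristic zero, we have
\[
\Lambda:=\Gamma(K(V,i),\OO)\simeq\Tot\OO(K_\bullet)\simeq\Sym(V^\vee[-i]),
\]
and the canonical map $K(V,i)(R)\to\Map_{\CAlg(\Mod_k)}(\Lambda,R)$ is an equivalence (see \cite[Section 2.2]{ToA}, \cite[Section 4.4]{DAG}).

\begin{Lemma}
\label{gerbe}
Let $p:Y\to X$ be a morphism of classical stacks of finite type.
Suppose that there is a smooth affine atlas $U\to X$ such that $U\times_XY\simeq U\times K(V,i)$ over $U$, where $i\ge2$.
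Then the square \textup{(\ref{square})} is a pullback. In particular, if $X$ is Tannakian, then so is $Y$.
\end{Lemma}

\Proof
Put $A=p_*\OO_Y$, and let $s:U\to Y$ be the smooth atlas given by the base point of $K(V,i)$.
By (A3), for $M\in\QC(Y)^{\ge0}$ the complex $(p_*M)|_U$ is the totalization of $\Gamma(U\times K_\bullet,M)$.
This has two consequences.
\begin{enumerate}
\item[(a)] We have $A|_U\simeq\OO_U\otimes_k\Lambda$. For $N$ in the heart of $\QC(X)$, the map $A\otimes N\to p_*p^*N$ is an equivalence.
Indeed, on $U$ the target is the cochain complex of the cosimplicial module $N|_U\otimes_k\OO(K_\bullet)$.
\item[(b)] For $M\in\QC(Y)^{\ge0}$ we have $H^0(p_*M)|_U\simeq s^*H^0(M)$, because $K_0=K_1=0$.
Hence $p_*$ is conservative on complexes that are bounded below.
\end{enumerate}

Let $\AAA=\Mod_A(\QC(X))$.
We equip it with the $t$-structure whose connective part is generated under colimits and extensions by the objects $A\otimes N$ with $N$ connective \cite[1.4.4.11]{HA}.
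An object lies in $\AAA^{\ge0}$ if and only if its underlying complex lies in $\QC(X)^{\ge0}$.
So this $t$-structure is right complete, and $\AAA^{\le0}$ is a tensor category.
Consider the right $t$-exact tensor functor
\[
\Phi:\AAA\longrightarrow\QC(Y),\qquad N\mapsto p^*N\otimes_{p^*A}\OO_Y.
\]
Its right adjoint $\Psi$ is given by $p_*$.
We claim that $\Phi$ restricts to an equivalence $\AAA^{\ge0}\simeq\QC(Y)^{\ge0}$.

Let $N\in\AAA^{\ge0}$. We have $s^*\Phi(N)\simeq N|_U\otimes_\Lambda k$.
By the Koszul resolution of $k$, this complex has an exhaustive increasing filtration with graded pieces $N|_U\otimes_k\Sym^j(V^\vee[1-i])$, $j\ge0$.
Thus $\Phi(N)\in\QC(Y)^{\ge0}$.
Let $c(N)$ be the cofiber of the unit $N\to\Psi\Phi(N)$. It lies in $\AAA^{\ge-1}$.
By (a), $c(A\otimes H^0(N))=0$, where $H^0(N)$ is taken in $\QC(X)$.
Since $H^0(\Lambda)=k$ and $H^1(\Lambda)=0$, the cofiber $N'$ of $A\otimes H^0(N)\to N$ lies in $\AAA^{\ge1}$, and $c(N)\simeq c(N')$.
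Repeating this, we find that $c(N)\in\AAA^{\ge n}$ for every $n$, so $c(N)=0$.
Together with (b), this proves the claim.

Hence $\Phi$ is $t$-exact, and Lemma~\ref{completion} applies to $\AAA^{\le0}\to\QC(Y)^{\le0}$.
So $T_Y(R)$ is the space of right $t$-exact tensor functors $\AAA\to\Mod_R$.
By the definition of the $t$-structure, a tensor functor on $\AAA$ is right $t$-exact as soon as its restriction to $\QC(X)$ is.
By (\ref{modules}), the fiber of $T_Y(R)\to T_X(R)$ over $x^*$ is therefore $\Map_{\CAlg(\Mod_R)}(x^*A,R)$, for any $x\in X(R)$.

It remains to show that the space of lifts of $x$ to $Y$ maps to this space by an equivalence.
Both are \'etale sheaves in $R$, so we may assume that $x$ factors through $U$.
The map is then the equivalence $K(V,i)(R)\to\Map_{\CAlg(\Mod_k)}(\Lambda,R)$.
\QED

{\it Proof of Proposition~\ref{generic}.}
We use To\"en's stratification by gerbes \cite[Corollaire 2.5, Proposition 2.6 and its proof]{ToG}.
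After replacing $X$ by a nonempty open substack, it gives the following.
The Postnikov tower of fppf sheaves on discrete rings
\[
X=X_n\to X_{n-1}\to\cdots\to X_1\to X_0
\]
consists of stacks of finite type, $X_0$ is an algebraic space, and $X\to X_0$ is flat.
Moreover, for every affine scheme $u:U\to X$ and every $i\ge1$, the sheaf $\pi_i(X,u)$ is a flat group algebraic space of finite presentation over $U$.

Take $u$ smooth and $U$ integral.
Since $X$ is special, the generic fiber of $\pi_1(X,u)$ is affine.
For $i\ge2$, the generic fiber of $\pi_i(X,u)$ is commutative and unipotent, hence a vector group, as the characteristic is zero.
After shrinking $U$, we may assume that $\pi_1(X,u)$ is affine over $U$, that $\pi_i(X,u)\simeq U\times\GG_a^{r_i}$ for $i\ge2$, and that $U$ maps to an affine open subscheme of $X_0$.
We replace each $X_i$ by the image of $U$.

Now $X_1$ is a gerbe with affine inertia over a separated scheme, so it has affine diagonal.
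It is Tannakian by Theorem~\ref{onestack}.
For $i\ge2$, the stack $U\times_{X_{i-1}}X_i$ has a section over $U$, and its only nontrivial homotopy sheaf over $U$ is $\pi_i(X,u)$.
Hence it is $U\times K(\GG_a^{r_i},i)$.
This shows that $X_i\to X_{i-1}$ is smooth, so that $U$ is a smooth atlas of each $X_{i-1}$ and the fiber product above is also the derived one.
By Lemma~\ref{gerbe}, the stacks $X_2,\ldots,X_n=X$ are Tannakian.
\QED

\section{Gluing along a closed substack}
\label{gluesec}

In this section we prove Proposition~\ref{gluing}. We need three lemmas.

\subsection{The inverse image of a closed substack}

\begin{Lemma}
\label{ideal}
Let $X$ be a classical stack of finite type, and let $i:Z\to X$ be a Tannakian classical closed substack with complement $j:X^\circ\to X$.
Let $R$ be discrete and let $F\in T_X(R)$.
There is a finitely generated ideal $I\subset R$ such that $F_{R/I}$ lifts to $T_Z$, and $F_{R[1/f]}$ lifts to $T_{X^\circ}$ for every $f\in I$.
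\end{Lemma}

\Proof
Let $\III$ be the ideal sheaf of $Z$, and let $I$ be the image of $H^0(F(\III))\to R$.
Then $F(i_*\OO_Z)$ is a connective algebra whose $H^0$ is $R/I$.
The two lifting assertions follow from Lemma~\ref{immersion} and Lemma~\ref{support}.
It remains to prove that $I$ is finitely generated.

Since $Z$ is Tannakian, $F_{R/I}\simeq x^*$ for some $x\in X(R/I)$.
The module $I/I^2$ is a quotient of $H^0(x^*\III)$, so it is finitely generated.
Put $A=F(j_*\OO_{X^\circ})$. From $j_*\OO_{X^\circ}\otimes i_*\OO_Z=0$ we get $A\otimes_RR/I=0$.
This algebra is the filtered colimit of the algebras $A\otimes_RR/J$, where $J\subset I$ is finitely generated.
We can therefore choose a finitely generated $J\subset I$ with
\[
A\otimes_RR/J=0\qquad\text{and}\qquad I=J+I^2.
\]
We claim that $I=J$. Replacing $R$ by $R/J$, we may assume that $A=0$ and $I=I^2$.
Then $F(\Gamma_Z)\simeq R$.
Because $I=I^2$, the complexes whose cohomology is killed by $I$ form a stable subcategory of $\Mod_R$ which is closed under colimits.
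It contains every $F(i_*\OO_Z)$-module. By Lemma~\ref{support} it contains $R$. Hence $I=0$.
\QED

\subsection{Approximation by smooth algebras}

\begin{Lemma}
\label{versal}
Let $A$ be a discrete ring of finite type over $k$.
Let $Y$ be a Tannakian classical stack of finite type which is smooth over $\Spec A$.
For any $A$-algebra $C$, every $A$-morphism $\Spec C\to Y$ factors over $A$ through the spectrum of a standard smooth $A$-algebra.
\end{Lemma}

\Proof
By (A2), a map from a smooth $A$-algebra to $H^0(C)$ lifts to $C$, and two points of $Y(C)$ which agree over $H^0(C)$ are equivalent.
So we may assume that $C$ is discrete.
Since $Y$ commutes with filtered colimits, we may further assume that $C=P/(f_1,\ldots,f_r)$, where $P$ is a polynomial ring over $A$ in finitely many variables.

Consider the tower $\cdots\to P_2\to P_1\to C$ attached to $f_1,\ldots,f_r$.
Each map is a finite composite of square-zero extensions.
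By smoothness, the given point lifts to $\lim_nY(P_n)$.
By Proposition~\ref{formal}~(2), it lifts to $Y(\widehat{P})$.
As $P$ is noetherian, $\widehat{P}$ is the ordinary completion.
As $P$ is excellent, $A\to\widehat{P}$ is a regular map.
By Popescu's theorem, $\widehat{P}$ is a filtered colimit of standard smooth $A$-algebras \cite[Tags 07GC, 07CI]{Sta}.
The point of $Y(\widehat{P})$ is defined over one of them.
\QED

The next lemma combines the change of variables in the approximation theorems of Tougeron and Elkik (cf.\ \cite{El}) with N\'eron's dilatations.
We give the details, since $R$ need not be noetherian and its $f$-torsion may be unbounded.

\begin{Lemma}
\label{neron}
Let $R$ be a discrete ring, and let $\HR$ be its completion along $f\in R$.
Let $B$ be a standard smooth $R[1/f]$-algebra and let $\beta:B\to\HR[1/f]$ be a map of $R$-algebras.
Then there exist smooth $R$-algebras $E_0\to E_1\to\cdots$ with colimit $E$, and maps of $R$-algebras $E\to\HR$ and $B\to E[1/f]$, such that
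\begin{enumerate}
\item $R\dq f\to E\dq f$ is an equivalence,
\item the composite $B\to E[1/f]\to\HR[1/f]$ is homotopic to $\beta$.
\end{enumerate}
\end{Lemma}

\Proof
Put $H=H^0(\HR)$. We have $H/f^n=R/f^n$, and $f$ lies in the Jacobson radical of $H$.
The fibers of $R\to R[1/f]$ and $\HR\to\HR[1/f]$ agree.
Hence every $f$-power torsion element of $H$ is the image of such an element of $R$.

Write $B=R[1/f][x_1,\ldots,x_N]/(g_1,\ldots,g_c)$, where the $c\times N$ Jacobian matrix $J$ of $g=(g_1,\ldots,g_c)$ has a right inverse over $B$.
We rescale $x$, and then $g$, by powers of $f$.
We may then assume that $\beta(x)$ is the image of some $\xi\in H^N$, that $g$ has coefficients in $R$, and that $g(\xi)=0$ in $H^c$.
There are $h\ge0$ and an $N\times c$ matrix $M'$ over $H$ with $J(\xi)M'=f^h\cdot\mathrm{id}$.
Choose $a\in R^N$ and a matrix $M$ over $R$ which are congruent to $\xi$ and $M'$ modulo $f^{2h+1}$. Then
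\[
\xi=a+f^{2h+1}\zeta,\qquad g(a)=f^{2h+1}b,\qquad J(a)M=f^hD,
\]
where $\zeta\in H^N$, $b\in R^c$, and $D$ is a matrix over $R$ congruent to the identity modulo $f$.
Introduce variables $y=(y_1,\ldots,y_c)$ and $z=(z_1,\ldots,z_N)$. Taylor expansion gives
\begin{equation}
\label{taylor}
g(a+f^{h+1}My+f^{2h+1}z)=f^{2h+1}G(y,z),
\end{equation}
where $G=b+Dy+J(a)z+fq(y,z)$ for some $q\in R[y,z]^c$.
In particular $f^{2h+1}G(0,\zeta)=0$.
So $G(0,\zeta)$ is the image of an $f$-power torsion element of $R^c$, which we subtract from $b$.
Now $G(0,\zeta)=0$, and (\ref{taylor}) still holds over $R[1/f]$. We put
\[
E_0=R[y,z][1/\det(\partial G/\partial y)]/(G).
\]
This algebra is \'etale over $R[z]$.
Since $G\equiv b+y+J(a)z$ modulo $f$, we have $E_0/f=(R/f)[z]$, and the determinant is congruent to $1$ modulo $f$.
Hence $(y,z)\mapsto(0,\zeta)$ defines a map $E_0\to H$.
By (\ref{taylor}), the substitution $x\mapsto a+f^{h+1}My+f^{2h+1}z$ defines a map $B\to E_0[1/f]$.
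Its composite with $E_0[1/f]\to H[1/f]$ is $H^0(\beta)$.

Put $\zeta^{(0)}=\zeta$, and choose inductively $e_n\in R^N$ and $\zeta^{(n+1)}\in H^N$ with $\zeta^{(n)}=e_n+f\zeta^{(n+1)}$.
Consider the polynomial rings $R[z^{(n)}]$, where $z^{(0)}=z$, with the transition maps $z^{(n)}\mapsto e_n+fz^{(n+1)}$.
We put $E_n=E_0\otimes_{R[z]}R[z^{(n)}]$.
These algebras are smooth over $R$, and $z^{(n)}\mapsto\zeta^{(n)}$ gives compatible maps $E_n\to H$.
We have $E_n/f=(R/f)[z^{(n)}]$, and modulo $f$ the transition maps factor through $R/f$.
Thus $E/f=R/f$. Since $E$ is flat over $R$, this proves (1).

By (A2), each $E_n\to H$ lifts to $\HR$, uniquely up to homotopy.
Choosing such lifts and homotopies, we obtain $E\to\HR$.
The two maps in (2) agree on $H^0$, so they are homotopic by (A2) applied to $B$.
\QED

\subsection{Gluing along one function}

\begin{Proposition}
\label{onefunction}
Let $m$ and $X$ be as in Proposition~\ref{gluing}.
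Let $R$ be a discrete ring, $f\in R$ and $F\in T_X(R)$.
If $F_{R[1/f]}$ and $F_{R/f}$ are effective, then $F$ is effective.
\end{Proposition}

\Proof
Fix a smooth affine atlas $\pi:U\to X$.
Let $A$ be a discrete ring of finite type over $k$ with a map $\Spec A\to X$.
The stack $\Spec A\times_XU$ is smooth over $A$, classical, $(m-1)$-geometric and of finite type.
Its groups $\pi_i$ for $i\ge1$ are groups $\pi_{i+1}$ of $X$, so it is special.
By the assumption on $m$,
\begin{equation}
\label{fibers}
\Spec A\times_XU\ \text{ is Tannakian.}
\end{equation}
All completions below are taken along $f$.
By Lemma~\ref{nil}, each $F_{R_n}$ is effective.

{\it Step 1. The space $L_F(C)$ is empty or contractible for every $R$-algebra $C$.}
Let $x,y\in X(C)$ be points with $x^*\simeq y^*\simeq F_C$.
Consider the map of \'etale sheaves on $C$-algebras
\[
\theta:\Isom_X(x,y)\longrightarrow\Isom_{T_X}(x^*,y^*).
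\]
We have to show that $\theta$ is an equivalence on $C$.
By \'etale descent, we may assume that $x$ and $y$ lift to $U$.
The source of $\theta$ is then a fiber of $U\times_XU\to U\times U$.
By (\ref{fibers}), Remark~\ref{Tdescent} and Proposition~\ref{formal}~(2), it carries excision squares to pullbacks, and its value on $\widehat{C}$ is the limit of its values on the $C_n$.
The target of $\theta$ has the same two properties, by Remark~\ref{Tdescent}, Proposition~\ref{formal}~(1) and Proposition~\ref{groupoid}.
Finally, $\theta$ is an equivalence on $C_n$, $C[1/f]$ and $\widehat{C}[1/f]$, because $F$ is effective over these rings.
Hence it is an equivalence on $\widehat{C}$, and then on $C$.

Since $L_F$ is an \'etale sheaf, it now suffices to find a point of $L_F$ over a smooth cover of $\Spec R$.
We have one over $R[1/f]$.
The point of $X(R_1)$ determined by $F$ lifts to $U$ over an \'etale cover of $R_1$, and this cover is the base change of an \'etale $R$-algebra \cite[Tag 04D1]{Sta}.
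Replacing $R$ by this algebra, we may assume that the point lifts to $U(R_1)$.
For an $R$-algebra $C$, let $W(C)$ be the fiber of $U(C)\to T_X(C)$ over $F_C$.
There is a map $W\to L_F$, and $W$ carries excision squares to pullbacks by Remark~\ref{Tdescent}.

{\it Step 2. The space $W(\HR)$ is nonempty.}
The $F_{R_n}$ determine a point of $\lim_nX(R_n)$.
As $\pi$ is smooth, it lifts to a point $u$ of $\lim_nU(R_n)=U(\HR)$.
By Proposition~\ref{formal}~(1), there is a morphism
\[
\alpha:F_{\HR}\longrightarrow(\pi u)^*
\]
which is an equivalence over $\HR\dq f$.
Over $\HR[1/f]$, the source of $\alpha$ is a pullback functor, since $F_{R[1/f]}$ is effective.
So $\alpha$ is an equivalence there by Proposition~\ref{groupoid}.
A module which vanishes over both $\HR\dq f$ and $\HR[1/f]$ is zero.
Hence $\alpha$ is an equivalence, and we obtain a point $w\in W(\HR)$.
By Step 1, $F_{\HR}$ is effective.

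{\it Step 3. The functor $W$ commutes with filtered colimits.}
For any $R$-algebra $C$, the map $C\to C\otimes_R\HR$ gives an excision square. Hence
\[
W(C)\simeq W(C\otimes_R\HR)\times_{W(C\otimes_R\HR[1/f])}W(C[1/f]).
\]
The functor $F$ is effective over $\HR$ and over $R[1/f]$.
On algebras over either ring, $W$ is therefore represented by a base change of the smooth morphism $\pi$.
The assertion follows from (A2).

{\it Step 4. Conclusion.}
The point of $X(R[1/f])$ determined by $F$ factors through $\Spec A$ for some discrete ring $A$ of finite type over $k$.
On $R[1/f]$-algebras, $W$ is represented by the base change of $\Spec A\times_XU$.
By (\ref{fibers}) and Lemma~\ref{versal}, there are a standard smooth $R[1/f]$-algebra $B$, a point $w_B\in W(B)$, and a map $\beta:B\to\HR[1/f]$ which carries $w_B$ to the image of $w$.
Let $E=\colim E_n$ be given by Lemma~\ref{neron}.
The map $E\to\HR$ gives an excision square, so that
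\[
W(E)\simeq W(\HR)\times_{W(\HR[1/f])}W(E[1/f]).
\]
The point $w$ and the image of $w_B$ define a point of this space.
By Step 3, $W(E_n)$ is nonempty for some $n$.
The smooth $R$-algebra $E_n$ maps to $E/f=R/f$, so the image of $\Spec E_n$ in $\Spec R$ contains the zero locus of $f$.
Thus $L_F$ has a point over a smooth cover of $\Spec R$.
\QED

{\it Proof of Proposition~\ref{gluing}.}
Let $F\in T_X(R)$. By Lemma~\ref{nil}, we may assume that $R$ is discrete.
Let $I=(f_1,\ldots,f_r)$ be the ideal given by Lemma~\ref{ideal}, and put $R^{(j)}=R/(f_1,\ldots,f_j)$.
By Lemma~\ref{immersion}, $F$ is effective over $R^{(r)}$ and over each $R^{(j-1)}[1/f_j]$.
By Proposition~\ref{onefunction} and descending induction on $j$, it is effective over $R^{(0)}=R$.
\QED

\section{The converse and applications}
\label{conversesec}

\subsection{Necessity of the condition}

For $1$-stacks and abelian categories of sheaves, Hall and Rydh showed that non-affine stabilizers obstruct Tannaka duality \cite[Section 10]{HR}.
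For complexes and for higher homotopy groups, we use torsion points and Moore spaces.

\begin{Proposition}
\label{necessary}
Let $X$ be an Artin stack, $K$ an algebraically closed field over $k$, $x\in X(K)$ and $i\ge1$.
Suppose that $\pi_i(X(K),x)\to\pi_i(T_X(K),x^*)$ is injective.
Then $G=\pi_i(X,x)$ is affine if $i=1$, and unipotent if $i\ge2$.
\end{Proposition}

\Proof
We have $G(K)=\pi_i(X(K),x)$, since $K$ is algebraically closed.
Let $\gamma\in G(K)$ satisfy $\gamma^n=1$ for some $n\ge1$.
If $i=1$, assume also that $\gamma$ acts trivially on $H^*(x^*N)$ for every $N\in\QC(X)$.
We claim that $\gamma=1$.

The class $\gamma$ extends to a pointed map $M\to X(K)$ from the Moore space $M=S^i\cup_ne^{i+1}$.
The composite $M\to T_X(K)$ is the same as a right $t$-exact tensor functor $\QC(X)\to\Fun(M,\Mod_K)$.
All objects in its image have constant cohomology local systems.
This holds by assumption if $i=1$, and because $M$ is simply connected if $i\ge2$.
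As $M$ is a rationally acyclic finite complex, the constant functor $\Mod_K\to\Fun(M,\Mod_K)$ is fully faithful.
Its image is closed under extensions, limits and colimits.
By Postnikov towers, it contains every object with constant cohomology local systems.
Hence our tensor functor factors through $\Mod_K$, which means that $M\to T_X(K)$ is null-homotopic.
By injectivity, $\gamma=1$.

Next, we note that a commutative algebraic group over $K$ without nontrivial torsion points is unipotent.
Indeed, connected commutative groups have divisible groups of $K$-points.
So torsion points of the component group and of the abelian quotient lift to torsion points.
Therefore the component group, the abelian quotient and the maximal torus are all trivial.
Together with the claim, this settles the case $i\ge2$.

Let $i=1$. There is a connected commutative normal subgroup $G'\subset G$ such that $\Gamma(G',\OO)=K$ and $G/G'$ is affine (see \cite{Br}).
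For a discrete $K$-algebra $C$, the group $\pi_1(X(C),x)$ acts on $H^j(x^*N)\otimes_KC$, naturally in $C$.
The matrix coefficients of this action are thus regular functions on $G$, and they are constant on $G'$.
So $G'(K)$ acts trivially.
By the claim, $G'$ has no nontrivial torsion point. It is then unipotent, hence affine, hence trivial.
\QED

\begin{Theorem}
\label{main}
Let $X$ be an Artin stack locally of finite type over $k$. The following are equivalent.
\begin{enumerate}
\item $X$ is special.
\item For every prestack $S$, the map $\Map(S,X)\to\Fun^\otimes(\QC(X)^{\le0},\QC(S)^{\le0})$ is an equivalence of $\infty$-categories.
\item For every algebraically closed field $K$ over $k$, the map $X(K)\to T_X(K)$ is injective on $\pi_i$ for all $i\ge1$ and all base points.
\end{enumerate}
\end{Theorem}

\Proof
Assume (1). For affine $S$, the map in (2) is an equivalence onto the underlying space by Theorem~\ref{sufficient}.
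Its target is then an $\infty$-groupoid by Proposition~\ref{groupoid}.
For general $S$, both sides are the limits of their values on the affine schemes over $S$. This proves (2).
Clearly (2) implies (3), and (3) implies (1) by Proposition~\ref{necessary}.
\QED

\subsection{Reconstruction and moduli of objects}
\label{appsec}

Taking $S$ to be a special Artin stack in Theorem~\ref{main}, we obtain Corollary~\ref{intromain2}~(1).
In particular, two special Artin stacks are equivalent as soon as their $k$-linear symmetric monoidal $\infty$-categories of quasi-coherent complexes are equivalent by a $t$-exact functor.
The duality can also be stated with small categories.

\begin{Corollary}
Let $X$ be a special classical stack of finite type, and let $S$ be a prestack. Then
\[
\Map(S,X)\simeq\Fun^\otimes_{\mathrm{rex}}(\APerf(X)^{\le0},\APerf(S)^{\le0}).
\]
If $X$ is smooth over $k$, the same holds with $\Perf$ in place of $\APerf$.
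\end{Corollary}

\Proof
We may assume that $S$ is affine.
Pullback functors preserve almost perfect and perfect complexes, so this follows from Theorem~\ref{main} and Lemma~\ref{aperf}.
\QED

\begin{Corollary}
Let $\mathcal{B}$ be a $k$-linear dg category of finite type, and let $\MMM_{\mathcal{B}}$ be its derived moduli stack of objects.
For every prestack $S$ we have
\[
\Map(S,\MMM_{\mathcal{B}})\simeq\Fun^\otimes(\QC(\MMM_{\mathcal{B}})^{\le0},\QC(S)^{\le0}).
\]
For $\mathcal{B}=k$, evaluation on the universal complex identifies the right-hand side with the space of perfect complexes on $S$.
\end{Corollary}

\Proof
By \cite[Theorem 3.6 and Section 3.3]{TVa}, $\MMM_{\mathcal{B}}$ is an Artin stack locally of finite type.
At a geometric point $E$, the group $\pi_1$ is the unit group of the finite dimensional algebra $\operatorname{Ext}^0(E,E)$.
For $i\ge2$, the group $\pi_i$ is the vector group $\operatorname{Ext}^{1-i}(E,E)$.
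Thus $\MMM_{\mathcal{B}}$ is special, as noted in \cite{ToG}, and Theorem~\ref{main} applies.
\QED

\end{document}
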